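\documentclass[12pt]{amsart}
\usepackage{amssymb,a4wide,hyperref}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Kl}{\operatorname{Kl}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Ls}{\mathcal{L}}
\newcommand{\m}{\mathbf{m}}
\renewcommand{\O}{\mathcal{O}}
\renewcommand{\H}{\mathcal{H}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

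\title[The quartic Shimura lift to $\SO(2r+1)$]{On the quartic Shimura lift to $\SO(2r+1)$:\\ the Fundamental Lemma and a theta period}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The classical Shimura lift and its cubic analogue for $\SL_2$ are detected by periods. We give a period for a cover of degree greater than two in every rank. The lift goes from the fourfold cover of $\Sp_{2r}$ to $\SO_{2r+1}$, and the period is taken against the theta representation of the double cover of $\GL_{2r+1}$. We set up a relative trace formula and prove its Fundamental Lemma for the full spherical Hecke algebra, in positive characteristic and in large residual characteristic. Over global fields containing the eighth roots of unity, we deduce the lift for generic representations satisfying a bound at one place, and show that cuspidal lifts have nonzero period. We characterize the image by a relative character, and by the period alone under a local hypothesis that includes the everywhere unramified case.
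\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Shimura's correspondence \cite{Shi} relates automorphic forms on the double cover of $\SL_2$ to those on $\PGL_2$. Waldspurger \cite{Wa} described its image by a period, and Jacquet \cite{Ja} recovered that description from a relative trace formula.

Savin's isomorphisms of Hecke algebras \cite{Sa} predict such a lift for covers of every degree. For general linear groups, Flicker \cite{Fl} treated $\GL_2$, and Flicker--Kazhdan \cite{FK} and Mezo \cite{Me} obtained results in higher rank with restrictions on the degree. For symplectic groups, Gan and Ichino \cite{GI} treated the double cover, and Kaplan \cite{Kap2} developed $L$-functions aimed at higher covers. Periods are scarce once the degree exceeds two. Ginzburg, Rallis and Soudry \cite{GRS} found one for the cubic cover of $\SL_2$; see also Mao and Rallis \cite{MR}. Bump, Friedberg and Ginzburg \cite{BFG} conjectured one for the cubic cover of $\SL_3$, and Friedberg and Offen \cite{FO1,FO2} proved the Fundamental Lemma for it. They point out that no extension to higher rank or higher degree was known, even conjecturally.

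Here we treat an infinite family. Let $F$ be a global field containing a primitive eighth root of unity, $\A$ its adeles, and $\psi$ a nontrivial character of $F\backslash\A$. Let $m=2r+1$, let $G$ be the split group $\SO_m$, and let $G'$ be the fourfold cover of $\Sp_{2r}$. Both have dual group $\Sp_{2r}(\C)$. An automorphic representation $\pi$ of $G(\A)$ is a \emph{Shimura lift} of a genuine representation $\sigma$ of $G'(\A)$ if their Satake parameters agree almost everywhere.

Let $\Theta$ be the theta representation of the double cover of $\GL_m(\A)$ \cite{KP}. This cover splits over $G(\A)$, in a way depending on $\psi$. The period is
\begin{equation}\label{period}
\mathcal P(\theta,\varphi)=\int_{G(F)\backslash G(\A)}\theta(g)\overline{\varphi(g)}\,dg,\qquad\theta\in\Theta .
\end{equation}
It is suggested by a dimension count. The nilpotent orbit $(2^r,1)$ attached to $\Theta$ has dimension $\dim G+\operatorname{rk}G$, just as the minimal orbit of $\SO_8$ does for $\PGL_3$.

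Write $\W$ for the $\psi$-Whittaker coefficient on either group. A representation in the discrete spectrum is \emph{generic} if $\W$ is nonzero on it. On $G$ we realize generic representations in the orthogonal complement of the forms with vanishing Whittaker function. For a generic cuspidal $\pi$, let $\Pi$ be the sum of the generic cuspidal representations nearly equivalent to $\pi$. Over a number field $\Pi=\pi$ \cite{JS}. Put $I_\Pi(\theta)=\sum_\varphi\mathcal P(\theta,\varphi)\W(\varphi)$, summed over an orthonormal basis of $\Pi$.

A Satake parameter $(z_i^{\pm1})$ is \emph{small} if $q^{-1/2}<|z_i|<q^{1/2}$ for all $i$. A finite place is \emph{good} if Theorem~\ref{FL} applies to it; almost all places are good. Regular vectors are defined in Section~\ref{geom}.

\begin{theorem}\label{main}
Let $r\ge1$.
\begin{enumerate}
\item Let $\sigma$ be a generic genuine representation in the discrete spectrum of $G'(\A)$ which is unramified with small parameter at some good place. Then $\sigma$ has a generic Shimura lift in the discrete spectrum of $G(\A)$. The lift is cuspidal if that parameter is tempered.
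\item A generic cuspidal representation $\pi$ of $G(\A)$ is the Shimura lift of a generic discrete $\sigma$ if and only if $I_\Pi$ is nonzero on a regular vector. In particular, if $\pi$ is such a lift, then the period \eqref{period} is nonzero on $\Pi$.
\item Suppose moreover that $\pi$ is spherical at the archimedean places and an irreducible principal series at the finite places. Then $\pi$ is the Shimura lift of a generic discrete $\sigma$ if and only if the period \eqref{period} is nonzero on $\Pi$.
\end{enumerate}
\end{theorem}

We expect (3) without the local hypothesis, but do not prove this. The main local result, Theorem~\ref{FL}, is the Fundamental Lemma for the regular orbits, for all $r$ and all spherical Hecke functions.

As in \cite{FO1}, we compare a Kuznetsov distribution with the Whittaker coefficient of a restricted theta function. For the unit element we use Ng\^o's method of iterated Fourier transforms \cite{Ngo}, which Do \cite{Do1,Do2} applied to the double cover of $\GL_n$. That method starts from a simple perverse sheaf. Neither of our sums is visibly of this kind, and the main new step is to show that the Fourier transforms kill the discrepancy. We pass to the Hecke algebra by a global argument in the spirit of Clozel and Labesse \cite{Cl,La}, and to characteristic zero by the transfer principle of Cluckers and Loeser \cite{CL}. Mao and Wan \cite{MaW} have recently given a different method for Fundamental Lemmas of Kuznetsov type, and indicate that it applies to certain double covers.

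Part I gives the geometric expansions. Part II proves the Fundamental Lemma. Its ingredients are in Section~\ref{ingr}, the two integrals are treated in Sections~\ref{secJ} and~\ref{secI}, and they are compared in Sections~\ref{unit} and~\ref{hecke}. Part III proves Theorem~\ref{main}.

\section*{\it Part I. Global Theory: The Geometric Expansions}

\section{The theta representation}

\subsection{Conventions}
All fields contain a primitive eighth root of unity. Thus $-1$ is a fourth power, $2$ and $\sqrt{-1}$ are squares, and archimedean places are complex. We write $(\,,)_2$ and $(\,,)_4$ for the Hilbert symbols, and $\gamma(t)\in\{\pm1\}$ for the Weil factor of $\psi$, normalized by $\gamma(1)=1$.

We use the Matsumoto covers and their Steinberg elements $x_\alpha,w_\alpha,h_\alpha$, and obtain $\widetilde\GL_m$ from the double cover of $\SL_{m+1}$. Unipotent subgroups, rational points, and integral points in odd residual characteristic are lifted canonically. Squares of diagonal matrices are lifted as products of elements $h_\alpha(t^2)$. In $\widetilde\GL_m$, diagonal matrices $s,s'$ with $\det s'=1$ have commutator $\prod_i(s_i,s_i')_2$.

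Index the coordinates of $F^m$ by $1,\dots,r,0,-1,\dots,-r$, and let $G$ preserve $\sum x_ix'_{-i}$. Positive roots are defined by the order $1\prec\dots\prec r\prec0\prec-r\prec\dots\prec-1$. Put
\[
\m(g)=\diag(g,1,{}^tg^{-1}),\qquad v(b)=1-\sum_i b_iE_{0,-i},\qquad d(y)=h_{0,-1}(y_1)\cdots h_{0,-r}(y_r).
\]
Let $LH$ be the parabolic subgroup of $\GL_m$ of type $(r,r+1)$. The characters of its abelian radical $H$ are $\psi_M(h)=\psi(\tr hM)$, with $M$ an $(r+1)\times r$ matrix. We write $M=(\xi,A)$ if $M$ has top row ${}^t\xi$ and lower block $A$. Let $M_0=(0,1_r)$, and $M(l)=g_2^{-1}M_0g_1$ for $l=(g_1,g_2)\in L$. Identifying $y\in(F^*)^r$ with a diagonal matrix, we have $M(d(y))=(0,y)$. The subgroup $\SL_{r+1}\subset L$ is transitive on matrices of rank $r$, with unipotent stabilizers.

\subsection{A model}
Let $F$ be non-archimedean and $\Theta=\Theta_m$. We use the following facts \cite{KP,BG,Kab}; see \cite{Kap1} for dyadic fields.
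\begin{enumerate}
\item[($\Theta$1)] $\Theta$ is irreducible and unitary. For a standard parabolic subgroup $Q$, squares in the center of its Levi factor act on the unnormalized Jacquet module by $\delta_Q^{1/4}$. The other exceptional representations are twists of $\Theta$ by characters of the determinant.
\item[($\Theta$2)] Take the coinvariants of $\Theta$ for the unipotent group of the first row and the character $\psi(u_{12})$. The unipotent group of the second row acts trivially on them, and $\widetilde\GL_{m-2}$ acts by $\Theta_{m-2}\otimes|\det|^{-1/2}$.
\item[($\Theta$3)] If the residual characteristic is odd and $\psi$ is unramified, then the spherical vector $\theta_0$ has nonzero image in these coinvariants.
\end{enumerate}
Let $Z$ be the root group of $E_{1,-1}$, which is the center of a Heisenberg group. By ($\Theta$2) and the Stone--von Neumann theorem, for $y_1\neq0$ and up to a positive twist,
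\begin{equation}\label{svn}
\Theta_{Z,\psi(y_1\cdot)}\cong\mathcal S(F^{m-2})\otimes\Theta_{m-2}.
\end{equation}

\begin{lemma}\label{model}
The space of $(H,\psi_{M_0})$-equivariant functionals on $\Theta$ is a line $\C\Lambda$. If $s$ is diagonal and $M(s)=(0,y)$, then $\Lambda\circ s=\epsilon\,j(s)^{1/2}\Lambda\circ d(y)$, where $j(s)$ is the Jacobian of $s$ on the space of matrices $M$ and $|\epsilon|=1$. If $s$ is a square, then $\epsilon=1$. In the situation of $(\Theta3)$ we may normalize $\Lambda(\theta_0)=1$.
\end{lemma}

\begin{proof}
The group $H$ meets the Heisenberg group in a maximal abelian subgroup, whose coinvariants on $\mathcal S(F^{m-2})$ form a line. Uniqueness, positivity on squares and nonvanishing on $\theta_0$ follow from \eqref{svn} by induction. The vectors with $H$-spectrum in rank $r$ are therefore the compactly supported sections of a line bundle. An $LH$-invariant inner product on them is given by integration over $M$, and this determines the absolute value.
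\end{proof}

For $F=\C$, the representation $\Theta$ is unitarily induced from the trivial character of the parabolic opposite to $LH$. It contains $\mathcal S(H)$, and there $\Lambda$ is the Fourier transform at $M_0$.

\begin{lemma}\label{split}
The cover has a unique splitting over $G(F)$ such that
\begin{equation}\label{normal}
\Lambda\circ\m(t)=|\det t|^{r+1/2}\Lambda\circ d(t^2),\qquad t\in(F^*)^r.
\end{equation}
Over a global field the product of these splittings is the canonical lift on rational points. In the situation of $(\Theta3)$, the group $G(\O)$ fixes $\theta_0$.
\end{lemma}

\begin{proof}
The cover splits over $\operatorname{Spin}_m(F)$ because the Dynkin index is even. The center maps to $h_{r,-r}(-1)^2=1$, so we obtain a splitting over the spinor kernel. It extends to $G(F)$ by $t\mapsto\gamma(t)h_{1,-1}(t)$, compatibly with rational points. For this splitting \eqref{normal} holds up to a character of $t$. By Lemma~\ref{model} the character is quadratic, and it is invariant under permutations. So it is a quadratic character of the spinor norm $\det t$, and we twist by it. Globally it is trivial on $F^*$, since the global Fourier coefficient is invariant under the rational stabilizer of $M_0$. The last claim follows from \eqref{normal} with $t$ a unit.
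\end{proof}

\section{The two distributions}\label{geom}

Let $N_r\subset\GL_r$ be the upper unipotent group. The maximal unipotent subgroups of $G$ and $G'$ are $N=\m(N_r)U$ and $N'=\m'(N_r)U'$. Here $\m'(g)=\diag(g,{}^tg^{-1})$, and $U'$ consists of the matrices $u'(X)=\left(\begin{smallmatrix}1&X\\&1\end{smallmatrix}\right)$ with $X$ symmetric. We use the characters
\[
\psi_N(\m(n)u)=\psi\Big(\sum n_{i,i+1}+u_{r,0}\Big),\qquad
\psi_{N'}(\m'(n)u'(X))=\psi\Big(\tfrac{\sqrt{-1}}2\sum n_{i,i+1}+\tfrac18X_{rr}\Big).
\]
The second is rationally conjugate to the standard one. Let $\V$ be the genuine representation of $G'$ compactly induced from $\psi_{N'}$. Let $w(y)=\prod_iw_i(-y_i^{-1})$, where $w_i$ and $h_i$ refer to the $i$-th long root. The local orbital integrals are
\[
I(y,\theta)=\int_{N/(N\cap H)}\Lambda(d(y)n\theta)\,\psi_N(n)^{-1}dn,\qquad
J(y,f)=\int_{N'}f(w(y)n)\,\psi_{N'}(n)^{-1}dn,
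\]
with self-dual measures on root groups.

A matrix $M=(\xi,A)$ is \emph{regular} if the leading principal minors of $A$ are nonzero. A vector $\theta$ is regular if its $H$-spectrum is a compact set of regular matrices, and $f\in\V$ is regular if it is supported in the big Bruhat cell. The map $(y,n)\mapsto M(d(y)n)$ identifies $(F^*)^r\times N/(N\cap H)$ with the regular matrices having $A$ symmetric. Hence, on either side, every function in $C_c^\infty((F^*)^r)$ is the orbital integral of a regular vector.

In the unramified situation let $f_0\in\V$ be the normalized spherical function supported on $\mu_4N'\Sp_{2r}(\O)$. A global pure tensor is regular if its components are regular on a nonempty finite set containing all places that are not good, and are $\theta_0$ or $f_0$ elsewhere.

Globally, let $I(\theta)=\W(\theta|_{G(\A)})$ and $J(f)=\W(\Phi_f)$, where $\Phi_f$ is the Poincar\'e series of $f$.

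\begin{proposition}\label{expansion}
Let $\theta$ and $f$ be pure tensors with regular components at the archimedean places and at one finite place. Then
\[
I(\theta)=\sum_{y\in(F^*)^r}\prod_vI(y,\theta_v),\qquad J(f)=\sum_{y\in(F^*)^r}\prod_vJ(y,f_v).
\]
\end{proposition}

\begin{proof}
Expand $\theta$ along $H$. Only regular $M$ occur, and integration over $N\cap H$ keeps those with $A$ symmetric. These form free orbits of $N/(N\cap H)$ with representatives $(0,y)$. Unfold, and factor the global coefficient as $\prod\Lambda_v$ by Lemma~\ref{model}. The second formula is the Bruhat decomposition.
\end{proof}

Put $\Delta_i=y_1\cdots y_i$, and define the transfer factor
\[
\tau(y)=\psi\Big(\frac{-1}{4y_r}\Big)\tau_0(y),\qquad
\tau_0(y)=|\Delta_1\cdots\Delta_{r-1}|^{1/2}\,\gamma(y_{r-1})\gamma(y_{r-3})\cdots .
\]
We say that $\theta$ and $f$ \emph{match} if $I(y,\theta)=\tau(y)J(y,f)$ for all $y$. The product of the local transfer factors is $1$ for rational $y$.

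\section*{\it Part II. Local Theory: The Fundamental Lemma}

\section{Notation and main result}

Let $F$ be non-archimedean, with integers $\O$, uniformizer $\varpi$ and residue field $k$ of order $q$. For odd $q$, let $\chi$ be a quartic character of $k^*$ and $\eta=\chi^2$, both extended by zero. We write $K$ for the integral points of the group at hand and $K_n$ for its congruence subgroups.

For $t\in(F^*)^r$ let $T_t$ be the action of $\m(t)$ on $\Theta$, or of $\prod h_i(t_i^2)$ on $\V$, divided by the square root of the modular character of the Borel subgroup. By \eqref{normal} and a change of variables,
\begin{equation}\label{torus}
\begin{split}
I(y,T_t\theta)&=\prod_i(t_i,y_i)_2|t_i|^{r-i+2}\cdot I^t(t^2y,\theta),\\
J(y,T_tf)&=\prod_i(t_i,y_i)_2|t_i|^{2(r-i+1)}\cdot J^t(t^2y,f).
\end{split}
\end{equation}
The superscript means that the character in the integral is conjugated by the torus element.

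Let $q$ be odd. The Satake transform identifies both spherical Hecke algebras with the algebra $\H$ of Weyl invariant Laurent polynomials in $z_1,\dots,z_r$. Here $z^\lambda$ acts on Jacquet modules by $T_{\varpi^\lambda}$. This comes from an isomorphism of Iwahori--Hecke algebras, and Iwahori-fixed vectors inject into Jacquet modules as for linear groups \cite{Sa,Mc}. In particular, let $e_K$ denote averaging over $K$. Then the operators $h_\lambda=e_KT_{\varpi^\lambda}e_K$, for $\lambda$ dominant, form corresponding bases.

\begin{theorem}[The Fundamental Lemma]\label{FL}
There is a number $p_0(r)$ with the following property. Suppose that $F$ has positive characteristic, or residual characteristic greater than $p_0(r)$, and that $\psi$ has conductor $\O$. Then
\[
I(y,h\theta_0)=\tau(y)J(y,hf_0),\qquad h\in\H,\ y\in(F^*)^r.
\]
\end{theorem}

We write $I(y)$ and $J(y)$ for the integrals with $h=1$.

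\section{Ingredients for the comparison}\label{ingr}

In this section $q$ is odd and $\psi$ has conductor $\O$.

\subsection{The spherical theta function}
Put $W(g)=\Lambda(g\theta_0)$. For a partition $\mu_1\ge\mu_2\ge\cdots$ put $n(\mu)=\sum i\mu_i$.

\begin{lemma}\label{W}
\begin{enumerate}
\item For $l\in\widetilde L$, we have $W(l)=0$ unless $M(l)$ is integral.
\item On the group generated by the root groups of $LH$ not involving the indices $\pm i$, the function $W$ is its analogue in rank $r-1$.
\item Let $g\in\widetilde\SL_{r+1}$, and let $M(g)$ have elementary divisors $\varpi^{\mu_i}$ with $\mu_i\geq0$. Then $W(g)=0$ unless all $\mu_i$ are even. In that case $W(g)=\pm q^{n(\mu)/2}$, with the plus sign for $g=d(\varpi^\mu)$.
\item If $l$ is block diagonal of type $(r,1,r)$ and $M(l)=(0,A)$, then
\[
\int_{F^r}W(lv(b))\,db=|\det A|^{-1/2}W(l).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
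Invariance under $H(\O)$ gives (1), and \eqref{svn} gives (2). In (3) and (4) we may multiply by $K$ and by the stabilizer of $M_0$ to make $M=(0,\varpi^\mu)$. Suppose that $\mu_i$ is odd. The diagonal matrix with a nonsquare unit in positions $\pm i$ fixes $\Lambda$ and $\theta_0$, and it anticommutes with $d(\varpi^\mu)$. So all terms vanish.

Let $\zeta=\diag(\varpi^21_r,1_{r+1})$. The Iwahori-fixed vectors $\int_{H(\O)}h\zeta\theta_0\,dh$ and $q^{-r(r+1)/2}\theta_0$ have the same image in the Jacquet module by ($\Theta$1). Hence they are equal. With Lemma~\ref{model} this gives $W(d(\varpi^2y))=q^{r(r+1)/2}W(d(y))$ for integral $y$. Now (3) follows from (2) by induction.

For (4) we may take $l=\m(t)$. Compose the involution of $\GL_m$ that defines $G$ with conjugation by $\m(\sqrt{-1})$, and call the result $\iota$. It fixes the root groups of $E_{i,-i}$ and $E_{-i,i}$, and hence the lifts of $\m(t)$. By ($\Theta$1) it preserves $\Theta$ up to a twist. The functional $\int\Lambda\circ v(b)\,db$ is equivariant for $(\iota H,\psi_{M_0}\circ\iota^{-1})$ and takes the value $1$ on $\theta_0$. By uniqueness, $\int W(v(b)l)\,db=W(l)$. Moving $v(b)$ past $l$ gives (4).
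\end{proof}

\subsection{The rank one cases}
We need Sali\'e's identity
\[
\sum_{c\ne0}\eta(c)\psi_k(c+\beta/c)=\sum_z\psi_k(z^2)\sum_{s^2=\beta}\psi_k(2s),\qquad\beta\in k^*,
\]
for a nontrivial additive character $\psi_k$ of $k$. We also need a quartic analogue. For any function $\phi$ on $k$,
\begin{equation}\label{quartic}
\sum_{B\in k^*}\chi(B)\,\phi\Big(\frac{B+B^{-1}+2}4\Big)=\sum_{s\in k}\eta(1+s)\phi(s^2).
\end{equation}
Indeed, nonsquares $B$ cancel against their inverses. For $B=z^2$ put $s=(z+z^{-1})/2$. If $s\ne\pm1$, then $\eta(z)=\eta(1+s)$ and there are $1+\eta(s^2-1)$ values of $z$. So $s$ has weight $\frac12(\eta(1+s)+\eta(1-s))$. The same formula holds for $s=\pm1$, and \eqref{quartic} follows.

\begin{lemma}\label{rankone}
Both $I(y)$ and $J(y)$ vanish unless all $\Delta_i$ are integral. If $y_1$ is a unit, then $I,J,\tau$ equal their analogues for $(y_2,\dots,y_r)$. Suppose that $\Delta_j$ is a unit for all $j\ne i$. Then $I(y)=\tau(y)J(y)$ in the following cases.
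\begin{enumerate}
\item $i<r$ and $\val\Delta_i=1$. The value is nonzero exactly when $\Delta_{i-1}\Delta_{i+1}$ is a square.
\item $i=r$ and $\val\Delta_r=1$. The value is $\sum_{s\in k}\eta(1+s)\psi((s^2-1)/2y_r)$.
\item $i=r$ and $\val\Delta_r=2$. The value is $q(1+\psi(-1/2y_r))\ne0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The $\Delta_i$ are the leading minors of $A$ on one side, and of the lower left block of $n_1w(y)n_2$ on the other. If $\Delta_j$ is a unit, integrality forces the variables in the corresponding unipotent radical to be integral. With Lemma~\ref{W}(2) this gives the first two claims, and we may assume $i=1$. All symbols are computed from the relation
\begin{equation}\label{sl2}
h_\alpha(s)x_\alpha(b)=(s,b)_\alpha\,x_{-\alpha}(s^{-2}b^{-1})\,h_\alpha(sb)\,w_\alpha(1)\,x_{-\alpha}(b^{-1}).
\end{equation}
Here $(\,,)_\alpha$ is quartic for the long roots of $G'$ and quadratic otherwise.

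In case (1), the upper left block of $A$ is $\left(\begin{smallmatrix}y_1&s\\s&*\end{smallmatrix}\right)$ with $s^2\equiv-\Delta_2$. The stabilizer of $M_0$ lets us replace $d(y)\m(x_{12}(s/y_1))$ by $x_{-1,-2}(-s/y_1)d(y)x_{-2,-1}(-s/y_1)$. By \eqref{sl2}, the value of $W$ there is $\eta(s)$. On $G'$ the block is $\left(\begin{smallmatrix}y_1&b\\c&*\end{smallmatrix}\right)$ with $bc\equiv-\Delta_2$. Writing $h_2(y_2)=(y_1,\Delta_2)_4^{\pm1}h_2(y_1^{-1})h_2(\Delta_2)$ and using \eqref{sl2}, we obtain
\[
I=\sum_{s^2=-\Delta_2}\eta(s)\psi\Big(\frac{-s}{y_1}\Big),\qquad
J=\chi(\Delta_2)^{\pm1}\sum_{bc=-\Delta_2}\eta(c)\psi\Big(\frac{\sqrt{-1}(c-b)}{2y_1}\Big).
\]
By Sali\'e's identity both vanish unless $\Delta_2$ is a square. In that case $\eta(s)=\chi(\Delta_2)$, $\gamma(y_1)=\gamma(y_2)$ and $J=q^{1/2}\gamma(y_1)I$, as required.

In cases (2) and (3) we have $r=1$ and
\[
I=\sum_{\xi\bmod y}W(d(y)v(\xi/y))\psi\Big(\frac{\xi^2-2\xi}{2y}\Big),\qquad
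J=\sum_{B\in(\O/y)^*}(B,y)_4^{\pm1}\psi\Big(\frac{B+B^{-1}}{8y}\Big).
\]
For a unit $\xi$ the value of $W$ is $(y,\xi)_2$. Thus (2) is \eqref{quartic} with $s=\xi-1$. In (3), stationary phase and Lemma~\ref{W}(3) leave $\xi=0,1$ and $B=\pm1$, each with weight $q$.
\end{proof}

\subsection{A transform of sheaves}
Let $V=k^r$. Let $X'$ be the space of triples $(C,u,u^*)$ with $C\in\operatorname{End}V$ and $u,u^*\in V$. The group $\GL_r$ acts on it, contragrediently on $u^*$. Let $X\subset X'$ be the space of pairs $(S,\xi)=(S,\xi,\xi)$ with $S$ symmetric, acted on by $\operatorname O_r$. Let $a=(a_1,\dots,a_r)$, with $a_i\in k[x]$ monic of degree $i$, and let $\alpha\in(k^*)^r$. For a function $\phi$ on $X$ or $X'$ put
\[
\Kl\phi(a,\alpha)=\sum\phi(C,u,u^*)\,\psi_k\Big(\tfrac12u\cdot u^*-\tfrac12\alpha_r(u_r+u_r^*)-\tfrac12\sum_{i<r}\alpha_i(C_{i,i+1}+C_{i+1,i})\Big).
\]
The sum is over the points whose leading blocks satisfy $\det(x+C_i)=a_i$. The same formula defines a functor on $\ell$-adic complexes, for which we use \cite{BBD}.

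Functions are considered over all finite extensions $k'$ of $k$. A \emph{constant} is a factor $\pm\beta^{[k':k]}$. Equivariance refers to the double cover of the group obtained by extracting a square root of the determinant.

\begin{lemma}\label{ngo}
Up to a fixed shift and twist, $\Kl$ takes pure equivariant perverse sheaves to pure perverse sheaves of the same weight. A geometrically simple equivariant sheaf goes to zero, or to a sum of simple sheaves permuted transitively by sign changes of $\alpha$.
\end{lemma}

\begin{proof}
This is Ng\^o's argument \cite{Ngo}. Tensor with the local system of $\psi_k(\frac12u\cdot u^*)$ and take the Fourier transform in the vector variables. Restrict to the open set where the dual vectors have nonzero scalar product. As a quotient stack, this set is equivalent to its slice of dual vectors $\alpha_re_r$, modulo $\GL_{r-1}\times\{\pm1\}$ or $\operatorname O_{r-1}\times\{\pm1\}$. Now send $C$ to its block $C_{r-1}$, its off-diagonal last column and row, and $a_r$. This is a closed embedding. Repeat the Fourier transform, the restriction and the embedding in rank $r-1$, and so on. Every step preserves purity and perversity, and takes simple equivariant objects to simple objects or zero.
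\end{proof}

Let $0\ne R\subset V$. A function on $X'$ is \emph{degenerate along $R$} if it is supported where $CR\subset R$ and $u^*\perp R$, and is invariant under translating $u$ by $R$ and $C$ by $\Hom(V/R,R)$. On $X$ we require instead that $R$ be isotropic, that $SR\subset R$ and $\xi\perp R$ on the support, and that the function be invariant under translating $\xi$ by $R$ and $S$ by $R\cdot R^\perp$. Here $e\cdot f=e\,{}^tf+f\,{}^te$.

\begin{lemma}\label{degenerate}
The transform $\Kl$ kills degenerate functions.
\end{lemma}

\begin{proof}
Let $j$ be least with $R\subset\langle e_1,\dots,e_j\rangle$, and choose $e\in R$ with nonzero $j$-th coordinate. If $j=r$, translate $u$ or $\xi$ by multiples of $e$. If $j<r$, translate $C$ by multiples of $e\,{}^te_{j+1}$, or $S$ by multiples of $e\cdot e_{j+1}$. This fixes the blocks $C_i$ with $i\le j$. It changes the later blocks by maps that are strictly triangular for an invariant flag. So it preserves $a$, while the additive character varies nontrivially.
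\end{proof}

\begin{proposition}\label{criterion}
Let $p$ be a proper equivariant map from $Y$ to $X$ or $X'$, and let $d$ be the dimension of the target. Let $j:Y^\circ\to Y$ be a smooth invariant open subset of dimension $d+2e$. Let $\Ls$ be an equivariant Kummer sheaf on $Y^\circ$, and let $q^e\phi$ be the trace function of $p_!j_!\Ls$. Suppose that
\begin{enumerate}
\item $\phi$ is the trace function of an equivariant Kummer sheaf on a dense open set, and $\sum|\phi|^2=q^d(1+o(1))$ as the field grows;
\item $\Kl$ kills the difference of the trace functions of $p_*j_*\Ls^{\pm1}$ and $p_!j_!\Ls^{\pm1}$.
\end{enumerate}
Then $\Kl\phi=\Kl\phi_1$, where $\phi_1$ is the trace function of the intermediate extension of that Kummer sheaf.
\end{proposition}

\begin{proof}
Normalize the complex to be $p_!j_!\Ls[d+2e](d/2+e)$, and let $\mathcal F$ be the intermediate extension, normalized to be perverse of weight zero. Write the class of the complex as $[\mathcal F]+E_{\Ls}$. By (1), $\sum|\phi-\phi_1|^2=o(q^d)$. Trace functions of distinct geometrically simple pure perverse sheaves are asymptotically orthonormal after normalization \cite[\S1.7]{Katz}. Hence $E_{\Ls}$ has only negative weights, and its Verdier dual $\mathbb DE_{\Ls}$ only positive weights. The same holds for $\Ls^{-1}$. By duality, (2) says that $\Kl(\mathbb DE_{\Ls^{-1}})=\Kl(E_{\Ls})$. By Lemma~\ref{ngo} the two sides have no weight in common, so both vanish.
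\end{proof}

We will use one more fact. Let $g$ be a matrix of size $d$, and let $n(g)$ be the sum of $n(\mu)$ over its Jordan types at the geometric eigenvalues. The symmetric matrices $B$ with $Bg$ symmetric form a space of dimension $n(g)$. The centralizer of $g$ has dimension $2n(g)-d$.

\section{The integral $J$}\label{secJ}

In this section and the next, $F=k(x)$ and $\psi_v=\psi_k\circ\operatorname{Tr}\operatorname{Res}_v(\,\cdot\,dx)$. Given $(a,\alpha)$, put $a_0=1$ and
\[
t_i=\alpha_i\cdots\alpha_r,\qquad y_i=a_i/(t_i^2a_{i-1}).
\]
The group $K_1$ is taken at $\infty$. Let $\J(C,u,u^*)=\sum\chi(\det B)$, summed over the invertible symmetric $B$ with $BC$ symmetric and $Bu=u^*$.

\begin{lemma}\label{Jsum}
For one of the two choices of $\chi$, the product $\prod_{v\ne\infty}\tau_v(y)J_v(y)$ is a constant times $\Kl\J(a,\alpha)$.
\end{lemma}

\begin{proof}
Conjugation by $\m'(t)$ moves $t$ into the characters. The product of the $J_v$ is then a sum over $n_1,n_2\in N'(F)\cap K_1$ for which $n_1w(t^2y)n_2$ has polynomial entries. Comparing orders at $\infty$, we see that these elements are
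\[
\begin{pmatrix}B&0\\x+C&B^{-1}\end{pmatrix}=\m'(B)\,\bar u(xB+BC),
\]
with $B$ and $BC$ symmetric over $k$ and $\det(x+C_i)=a_i$. Here $\bar u$ is the transpose of $u'$.

The right side defines a rational lift that lies in $K$ at every finite place. By the product formula, we find the root of unity in the sum by comparing it at $\infty$ with $K_1w(x)K_1$. By Hensel's lemma $\bar u(xB+BC)$ is $K_1$-conjugate to $\bar u(xB)$. Write $B={}^th\beta h$ with $\beta$ diagonal. Modulo $K_1$ on both sides, our element is $\m'({}^th)\m'(\beta)w(x\beta)\m'(h)$. Now
\[
\m'(\beta)w(x\beta)=(\det\beta,x)_4^{\pm1}w(x),\qquad\m'({}^th)w(x)\m'(h)=\eta(\det h)w(x).
\]
So the root of unity is a quartic character of $\det B$. The additive character is
\[
\psi_k\Big(-\tfrac18\alpha_r^2\big(B_{rr}+(B^{-1})_{rr}\big)-\tfrac{\sqrt{-1}}2\sum_{i<r}\alpha_i(C_{i,i+1}-C_{i+1,i})\Big).
\]
Conjugating $C$ by $\diag(\sqrt{-1}^{\,r-i})$ brings its second part to the form in $\Kl$. Summing over $u$ with $u^*=Bu$ in $\Kl\J$ produces its first part, multiplied by $\eta(\det B)\psi_k(-\alpha_r^2/4)$ and a constant. Finally, $\prod_{v\neq\infty}\tau_v(y)$ is a constant times $\psi_k(-\alpha_r^2/4)$, by the product formula.
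\end{proof}

\begin{proposition}\label{Jpure}
Proposition~\ref{criterion} applies to $\J$.
\end{proposition}

\begin{proof}
Let $Y$ consist of the triples $(C,E,(u,u^*))$, where $E\subset V\oplus V^*$ is a Lagrangian stable under $C\oplus{}^tC$ and containing $(u,u^*)$. Let $Y^\circ$ be the locus where $E$ is the graph of an invertible $B$, and let $\Ls$ be the sheaf of $\chi(\det B)$. Then $Y^\circ$ is smooth of dimension $r^2+2r=\dim X'$.

If $u$ is cyclic for $C$, then $B$ is determined by $Bu$. To compute $\sum|\J|^2$, sum over pairs $B$ and $Bg$. For fixed $g$ there are $q^{n(g)}(1+O(q^{-1}))$ choices of $B$ and $q^{n(g)}$ choices of $C$. Summing over conjugacy classes gives
\[
\sum|\J|^2=q^{r^2+r}\sum_{[g]}\chi(\det g)\,q^{\dim\ker(g-1)}\big(1+O(q^{-1})\big).
\]
There are $O(q^{r-e})$ classes with $\dim\ker(g-1)=e$. If $e<r$, all but $O(q^{r-e-1})$ of them are $1_e\oplus g'$ with $g'$ given by its characteristic polynomial. The sum of $\chi(\det g)$ over them is therefore $O(q^{r-e-1})$. So $g=1$ gives the main term, and (1) holds.

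For (2), fix $E$ in the boundary. Write $V=V_1\oplus V_2\oplus V_3$ so that $E=V_1\oplus\operatorname{graph}(B_0)\oplus V_3^*$, with $B_0$ invertible. A slice transversal to the $\GL_r$-orbit of $E$ is given by $B=\diag(Q,B_0,Q'^{-1})$, with $Q,Q'$ symmetric. On the slice, stability means that $QC_{11}$, $B_0C_{22}$ and $C_{33}Q'$ are symmetric and
\[
B_0C_{21}={}^tC_{12}Q,\qquad C_{31}=Q'\,{}^tC_{13}Q,\qquad C_{32}=Q'\,{}^tC_{23}B_0 .
\]
Thus the slice is a product, with $C_{12},C_{13},C_{23}$ and the vector in $E$ as free coordinates. By smooth base change, the stalk of $j_*\Ls^{\pm1}$ does not depend on them. If $V_1\ne0$, the contribution of $E$ is degenerate along $V_1$. The case $V_3\ne0$ is the transpose. Now apply Lemma~\ref{degenerate}.
\end{proof}

\section{The integral $I$}\label{secI}

\subsection{A formula for the theta function}
Let $C\in\operatorname{End}V$ and $\xi\in V$. Put $A=x+{}^tC$ and $b={}^tA^{-1}\xi$. The element $g=\diag(\det A,A^{-1})v(b)$ of $\SL_{r+1}(F)$ has $M(g)=(\xi,A)$. At $\infty$ it has a lift in $d(x,\dots,x)K_1$. Complete this to the rational lift, and put $\T(C,\xi)=\prod_{v\ne\infty}W_v(g)$.

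\begin{lemma}\label{Isum}
We have $\prod_{v\ne\infty}I_v(y)=\eta(t_1\cdots t_r)\Kl(\T|_X)(a,\alpha)$.
\end{lemma}

\begin{proof}
Move $t$ into the character by \eqref{torus}. The product is then a sum over rational points of $N/(N\cap H)$ lying in $K_1$. By Lemma~\ref{W}(1), only $M=(\xi,x+S)$ with $(S,\xi)\in X(k)$ contributes. Modulo $N\cap H$, an element of $U$ is $v(b)$ multiplied on the left by the element $(b,\frac12b\,{}^tb)$ of $H$. The latter contributes the residue of $\frac12{}^tbAb$, which is $\frac12\xi\cdot\xi$. The factor $\m(n)$ is moved into $\SL_{r+1}$ by the element $\diag(n,1,n)$, which fixes $\Lambda$. The residues of $n_{i,i+1}$ and $b_r$ are $S_{i,i+1}$ and $\xi_r$.
\end{proof}

\begin{lemma}\label{grass}
If $r=2s$, then
\[
q^{s(s-1)/2}\,\T(C,\xi)=\sum_{\xi\in E\subset V,\ \dim E=s}\eta(\det(E,CE)),
\]
where $\det(E,CE)=\det(f_1,\dots,f_s,Cf_1,\dots,Cf_s)$ for a basis $(f_i)$ of $E$.
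\end{lemma}

\begin{proof}
We claim that in every rank
\begin{gather}
\T(hCh^{-1},h\xi)=\eta(\det h)\T(C,\xi),\label{T1}\\
\T(C,e_r)=\T(C_{r-1},\xi'),\label{T2}\\
\textstyle\sum_\xi\T(C,\xi)=q^{r/2}\T(C,0).\label{T3}
\end{gather}
Here $\xi'$ is $Ce_r$ with its last entry removed.

For $h\in\GL_r(k)$, the element $\diag(h,1,h)$ fixes $\Lambda_v$ and $\theta_0$. Its commutator with $d(x,\dots,x)$ at $\infty$ is $\eta(\det h)$. This gives \eqref{T1}. The product over $v$ of Lemma~\ref{W}(4) gives \eqref{T3}.

For \eqref{T2}, clear the last column of $M(g)$ by subtracting polynomial multiples of row $0$. Then interchange rows $0$ and $r$, with a sign. These operations lie in $K$ at every finite place, so Lemma~\ref{W}(2) gives \eqref{T2} up to a sign that compares two lifts at $\infty$. As $C$ varies, each lift stays in one double coset of the unipotent stabilizer of $M_0$ and the pro-$p$ group $K_1\{1+\sum_j c_jE_{-j,0}:c_j\in k\}$. The cover splits over such a double coset, so the sign is independent of $C$. At $C=0$ it is a product of symbols $(\pm x^i,\pm x^j)_2=1$.

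The three relations determine $\T$. For $r=2s+1$, define the analogue of the right side to be $\sum_{\dim E=s}\eta(\det(E,\xi,CE))$. Both sums satisfy \eqref{T1} and \eqref{T3}. For even $r$, passing to $E/\langle e_r\rangle$ gives \eqref{T2}. For odd $r$, write $E$ as the graph of a linear form $\lambda$ on $\bar E\subset k^{r-1}$. The determinant becomes that of $C_{r-1}+\xi'\lambda:\bar E\to k^{r-1}/\bar E$, which is affine in $\lambda$. It is constant if $\xi'\in\bar E$, and otherwise it is nonconstant or zero. So \eqref{T2} holds with an extra factor $q^s$. The lemma follows by induction.
\end{proof}

\subsection{Restriction to symmetric matrices}

\begin{proposition}\label{Ipure}
For even $r$, Proposition~\ref{criterion} applies to $\T|_X$.
\end{proposition}

\begin{proof}
Let $Y$ consist of the triples $(S,E,\xi)$ with $\xi\in E$ and $\dim E=s$. Let $Y^\circ$ be the locus $\det(E,SE)\ne0$, and let $\Ls$ be the sheaf of $\eta(\det(E,SE))$. By Lemma~\ref{grass} the associated function is $\T|_X$.

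\emph{Condition} (1). If $\xi$ is cyclic, then $\T=\eta(\det(\xi,S\xi,\dots,S^{r-1}\xi))$ by \eqref{T1} and \eqref{T2}. Otherwise let $g$ be the restriction of $S$ to $(k[S]\xi)^\perp$, a space of dimension $e>0$. By Lemma~\ref{W}(3), $|\T|^2\le q^{n(g)}$, and $\T=0$ unless all Jordan blocks of $g$ have even size. So only $O(q^{e/2})$ conjugacy classes of $g$ occur.

Fix $g$. We count injections $\phi:k^e\to V$ with ${}^t\phi\phi g$ symmetric, then $S$ with $S\phi=\phi g$, then $\xi\perp\operatorname{im}\phi$, all modulo the centralizer of $g$. The map $\phi\mapsto{}^t\phi\phi$ is smooth. So the locus has dimension at most
\[
re-\tbinom{e+1}2+n(g)+\tbinom{r-e+1}2+(r-e)-(2n(g)-e)=\dim X-e-n(g).
\]
The noncyclic pairs therefore contribute $O(q^{\dim X-1})$ to $\sum|\T|^2$.

\emph{Condition} (2). Let $\beta(S,E)$ be the difference of the trace functions of $j_*\Ls$ and $j_!\Ls$. It does not depend on $\xi\in E$. Let $R=E\cap E^\perp$, and let $R_0$ be the largest $S$-stable subspace of $R$.

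First, $\beta=0$ if $R_0=0$. To see this, send $(S,g)$, with $g\in\GL_r$, to the component of $g^{-1}Sg$ in $\Hom(E,V/E)$. At $(S,1)$, the annihilator of the image of the differential consists of the alternating $\kappa$ that commute with $S$ and satisfy $\operatorname{im}\kappa\subset E\subset\ker\kappa$. Such a $\kappa$ has image in $R_0$. So the map is smooth there. On square matrices the sheaf of $\eta(\det)$ has $j_!=j_*$, because every singular matrix is fixed by a copy of $\mathbb G_m$ acting on the sheaf through $\eta$. The claim follows by smooth base change.

Second, $\beta$ is invariant under translating $S$ by $R_0\cdot R_0^\perp$. Translations by sections of the bundles $E\cdot E$ and $E^\perp\cdot E^\perp$ preserve the determinant. Since $R^\perp=E+E^\perp$, this gives invariance under $R\cdot R^\perp$. Restriction to $R$ identifies $(R_0\cdot R_0^\perp)/(R_0\cdot R^\perp)$ with $\Hom(R/R_0,R_0)$. The function $\beta$ is also invariant under the unipotent radical of the stabilizer of $R_0$ in $\operatorname O_r$. This group fixes $E$. Modulo $R_0\cdot R_0$ it translates $S$ by the commutators $[\kappa,S]$, with $\kappa\in\Hom(R_0^\perp/R_0,R_0)$. These commutators map onto $\Hom(R/R_0,R_0)$. Indeed, an element of the annihilator is a map $R_0\to R_0^\perp/R_0$ which commutes with $S$ and has image in $R/R_0$. It is zero by maximality of $R_0$.

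These translations do not change $R_0$. So for fixed $E$ and $R_0\ne0$, the contribution of $\beta$ is degenerate along $R_0$. Now apply Lemma~\ref{degenerate}.
\end{proof}

\section{The comparison for the unit element}\label{unit}

\begin{proposition}\label{product}
For even $r$ and all $(a,\alpha)$, we have $\prod_{v\ne\infty}I_v(y)=\prod_{v\ne\infty}\tau_v(y)J_v(y)$.
\end{proposition}

\begin{proof}
By Sections~\ref{secJ} and~\ref{secI}, each side is a constant times the trace function of a pure perverse sheaf whose simple constituents have supports of equal dimension. On the open set where $a_1\cdots a_r$ is squarefree, the two sides agree by Lemma~\ref{rankone}. At each point of this set they are products of rank one Kloosterman sums, so they are nonzero over some extension of $k$. Hence both sheaves are intermediate extensions from any dense open set. By Chebotarev's theorem and purity, their trace functions agree everywhere.
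\end{proof}

\begin{proposition}\label{unitFL}
Theorem~\ref{FL} holds for $h=1$ in positive characteristic.
\end{proposition}

\begin{proof}
First take $k((x))$ with the character defined by $dx$. Let $y$ have integral $\Delta_i$. We apply Proposition~\ref{product} in a large even rank $r'$, with $\alpha=1$. Put $e_j=\val\Delta_{j-r'+r}$ for $j>r'-r$, and $e_j=0$ otherwise. Take $a_{r'}=x^{e_{r'}}p_{r'}Q^2$, where $p_{r'}\neq x$ is irreducible of degree $1$ or $2$ and $Q$ is irreducible. For $j=1,\dots,r'-1$ in turn, choose $a_j=x^{e_j}p_j$ with $p_j$ a new monic irreducible, so that
\begin{enumerate}
\item $a_{j-2}a_j$ is a square modulo $p_{j-1}$, for $2\le j\le r'$;
\item $a_j/a_{r'}$ is $x$-adically close to $\Delta_{j-r'+r}/\Delta_r$, for $j\ge r'-r$;
\item the local integral at $p_{r'}$ is nonzero.
\end{enumerate}
For $j<r'$, condition (1) prescribes the quadratic character of $p_j$ modulo $p_{j-1}$. For $j=r'$, by reciprocity, it prescribes the quadratic character of $p_{r'-1}$ modulo $p_{r'}$. This is compatible with (3). Indeed, over a field of order $q$ the function $\kappa(t)=\sum_s\eta(1+s)\psi_k(ts^2)$ satisfies $\kappa(0)=0$, $\sum\kappa(t)=q$ and $|\sum\eta(t)\kappa(t)|=q^{1/2}$. So it is nonzero somewhere on each square class.

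Thus each $p_j$ is subject to one quadratic condition and, only for large $j$, a congruence with bounded modulus. Such primes exist by the Riemann hypothesis for Dirichlet $L$-functions of $k[x]$. In a small degree $n\ge2$ there are at least $(q^n-(n+2)q^{n/2})/2n>2$ choices, since $q\ge9$.

By Lemma~\ref{rankone}, the factors away from $x=0$ agree and are nonzero. Cancel them. By the same lemma and local constancy, what remains is $I(y)=\tau(y)J(y)$.

Now replace $\psi$ by $\psi(u\,\cdot)$, with $u$ a unit. On both sides this amounts to conjugation by an integral diagonal matrix. It replaces $y_i$ by $u^{-2(r-i)-1}y_i$ and introduces Hilbert symbols. So the identity holds up to a factor $\prod_i(u,\Delta_i)_4^{n_i}$, with $n_i$ independent of $y$. The nonzero cases of Lemma~\ref{rankone} show that this factor is $1$.
\end{proof}

\section{The comparison for the Hecke algebra}\label{hecke}

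\subsection{Jacquet modules}
Here $F$ is any non-archimedean field as in Section~2. We write $N$ for the maximal unipotent subgroup of either group. Let $D$ be a Whittaker functional on $\Theta$ or $\V$ that factors through an admissible representation of $G$ or $G'$. There is a unique functional $D_N$ on the Jacquet module such that $D(T_t\phi)=D_N(T_t\phi)$ for all sufficiently contracting $t$ \cite[\S6]{CS}; the proof applies to covers. The function $t\mapsto D_N(T_t\phi)$ is finite under translation, so it is determined by its contracting values. In the unramified situation,
\begin{equation}\label{spherical}
D(\phi)=D_N(\phi)\quad\text{for $K$-fixed }\phi .
\end{equation}
This is because, for dominant $t$, both sides can be computed with the Iwahori--Hecke operator of $t$, and these operators are invertible.

Let $I^0$ and $J^0$ be the orbital integrals with trivial character. They identify the Jacquet modules of the spaces of regular vectors with $C_c^\infty((F^*)^r)$. Smaller Bruhat cells do not contribute to $\V_N$. So the rule $I^0=\tau_0J^0$ defines an isomorphism
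\[
\beta:\V_N\to\Theta_N^{\rm reg}\subset\Theta_N .
\]
By \eqref{torus}, $\beta$ commutes with the $T_t$. Moreover, if regular vectors $\theta$ and $f$ correspond under $\beta$, then $T_t\theta$ and $T_tf$ match for sufficiently contracting $t$.

Let $P\in\H$ be the product of all Weyl conjugates of $(z_1\cdots z_j)^2-q^{-j}$, for $1\le j\le r$. It is nonzero at small parameters. Let $\epsilon_i$ denote the coordinate cocharacters.

\begin{lemma}\label{singular}
The module $\Theta_N/\Theta_N^{\rm reg}$ has a finite filtration with the following property. On each quotient, either some $T_{\epsilon_i(s^2)}$ acts by $|s|$, or some $T_{(\epsilon_i\pm\epsilon_j)(s^2)}$ acts by $|s|^2$. In the unramified situation, a power of $P$ therefore sends $\theta_0$ into $\Theta_N^{\rm reg}$.
\end{lemma}

\begin{proof}
Let $U_1\subset G$ be the unipotent radical of the stabilizer of the first coordinate line. It is Lagrangian in the Heisenberg group. By \eqref{svn}, the $U_1$-coinvariants of $\ker(\Theta\to\Theta_Z)$ are $C_c^\infty(F^*)\otimes\Theta_{m-2}$, up to quadratic twists. The matrix $A$ for $\Theta_{m-2}$ is the Schur complement of $A_{11}$. So regularity corresponds to regularity, and induction treats this part.

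The module $\Theta_{ZU_1}$ is a sheaf on the space $F^{m-2}$ of characters of the Heisenberg group that are trivial on $ZU_1$. The stalk at $0$ is a Jacquet module. On it $\epsilon_1(s^2)$ acts by $|s|^{m-1}$, by ($\Theta$1). By ($\Theta$2), the other stalks vanish except at isotropic vectors. These form one orbit, represented by $\psi(u_{12}+u_{-2,-1})$. By ($\Theta$2) for rows and for columns, this stalk is a quotient of the Jacquet module of type $(2,m-4,2)$. So $(\epsilon_1+\epsilon_2)(s^2)$ acts on it by $|s|^{2(m-2)}$. After normalization the two characters are $|s|$ and $|s|^2$. The contribution of the orbit is parabolically induced from its stalk, and the geometric lemma completes the proof.
\end{proof}

\subsection{Cuspidal test vectors}

\begin{lemma}\label{cusp}
Let $F$ have a fixed positive characteristic, let $q$ be large, and let $\psi$ be unramified. Each of $\Theta$ and $\V$ contains a regular vector that has a nonzero orbital integral and generates a cuspidal representation of $G$, respectively $G'$.
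\end{lemma}

\begin{proof}
After conjugating by the torus, we may use $\psi(\varpi^{-2}\,\cdot)$ in the Whittaker characters. A matrix $Y$ over $k$ defines the character $\omega_Y(g)=\psi(\varpi^{-2}\tr Y(g-1))$ of $K_1$. Let $\mathfrak s$ be the affine space of $X$ in the Lie algebra of $G$ or $G'$ such that $\omega_X$ is the Whittaker character on $N\cap K_1$. By Kostant's theorem, every regular semisimple class meets $\mathfrak s$ in one $N$-orbit. So a positive proportion of $\mathfrak s(k)$ is elliptic. If $X$ is elliptic, then $\omega_X$ is nontrivial on every unipotent radical, and an $\omega_X$-eigenvector generates a cuspidal representation.

For $G'$, consider the pairs $(X,g)$ with $X$ and $gXg^{-1}$ regular semisimple in $\mathfrak s$. For $G$, consider the matrices $Y=X+S$ with $Y^2=0$, where $X\in\mathfrak s$ is regular semisimple and $S$ is self-adjoint. The condition is $SX=-XS$ and $S^2=-X^2$. In both cases the fibers over $X$ are torsors under connected groups, so the variety is irreducible.

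The conditions that $g$ lie in the big cell, and that the lower left block $M$ of $Y$ be regular, are open. They are also nonempty. To see this, start with $X$ diagonal and $g$ the long Weyl element, or with $Y$ a sum of blocks on the indices $\pm i$. Conjugate by lower unipotent elements so as to add a generic multiple of the principal nilpotent, and rescale by the torus. By the Lang--Weil estimates, the open conditions hold at a $k$-point with $X$ elliptic.

For $G'$ take the $\omega_X$-eigenvector supported on $\mu_4N'gK_1$. For $G$, let $\zeta$ be as in Lemma~\ref{W}. The vector $\zeta\int_{\varpi^{-1}H(\O)}\psi_{M_0}(h)^{-1}h\theta_0\,dh$ is nonzero, and it is a $K_1$-eigenvector attached to a square-zero matrix of rank $r$. So a $\GL_m(\O)$-translate of it is an $\omega_Y$-eigenvector. Its spectrum is the set of matrices congruent to $\varpi^{-2}M$ modulo $\varpi^{-1}$, so it is regular. In both cases a suitable orbital integral is the integral of a nonzero constant over one coset of $N\cap K_1$.
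\end{proof}

\subsection{Proof of Theorem~\ref{FL} in positive characteristic}
We use the following facts about generic cuspidal representations of $G$ over a function field. They are tempered everywhere \cite{Lo}. Also, two nearly equivalent ones that have Iwahori-fixed vectors at $v$ have the same cuspidal support there \cite{Lo,GL}.

Realize the local field as a completion $F_v$ of a function field $F$. By local constancy we may assume that the additive character comes from a global one. Fix a finite set $\Sigma\not\ni v$ containing its ramified places, and fix matching regular vectors on $\Sigma$. By Lemma~\ref{cusp} we may take the vector in $\Theta$ cuspidal at one place and the vector in $\V$ cuspidal at another.

Let $\Omega$ be a finite set of places outside $\Sigma$. Put $\theta_0$ and $f_0$ at the remaining places. Then $I$ and $J$ become Whittaker functionals $I^\Omega$ and $J^\Omega$ at the places of $\Omega$. They factor through cusp forms of fixed level outside $\Omega$, hence through admissible representations. By Propositions~\ref{expansion} and~\ref{unitFL}, they agree on contracting translates of corresponding regular vectors. Therefore
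\begin{equation}\label{elementary}
I^\Omega_N\circ\beta=J_N^\Omega\quad\text{for every }\Omega .
\end{equation}
Put $e=\beta(f_0)-\theta_0\in(\Theta_v)_N$, and let $v\notin\Omega$. Apply \eqref{elementary} to $\Omega$ and to $\Omega\cup\{v\}$, and use \eqref{spherical} at $v$. This gives $I_N^{\Omega\cup\{v\}}(\phi\otimes e)=0$ for every $\phi$ in the regular part of the Jacquet module at $\Omega$. By Lemma~\ref{singular} we may take $\phi=z\theta_0$, for any $z\in\H_\Omega$ divisible by a high power of $\prod_{w\in\Omega}P_w$. We obtain
\[
\sum_\pi z(\pi)\,I^{\{v\}}_{\pi,N}(e)=0 .
\]
The sum is over the finitely many generic cuspidal $\pi$ with the given level on $\Sigma$, an Iwahori-fixed vector at $v$, and no other ramification. Here $I_\pi$ is the contribution of $\pi$.

Choose $\Omega$ to separate their near equivalence classes. By the facts above, we can choose $z$ so that $z(\pi)$ is the value of $h$ at the cuspidal support of $\pi_v$, for every such $\pi$. Hence $I_N^{\{v\}}(he)=0$. By \eqref{spherical} and \eqref{elementary}, $I^{\{v\}}(h\theta_0)=J^{\{v\}}(hf_0)$.

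Now choose a rational $y$ that is close to the given point at $v$ and at which the two cuspidal vectors have nonzero orbital integrals. Let $\Sigma$ contain every place other than $v$ where $y$ is not a unit, and one further place. Choose the remaining vectors with nonzero orbital integrals at $y$. The sums in Proposition~\ref{expansion} are finite, because the $\Delta_i$ lie in a compact subset of $\A$. Shrinking the support at the further place leaves only the term $y$. Cancelling the nonzero factors away from $v$ proves the theorem.\qed

\subsection{Proof of Theorem~\ref{FL} in characteristic zero}
By the transfer principle \cite{CL}, a motivic exponential function that vanishes over the local fields of positive characteristic vanishes over all local fields of large residual characteristic. We apply it to $I(y,h_\lambda\theta_0)-\tau(y)J(y,h_\lambda f_0)$, with $\lambda\in\mathbb Z^r$ as a variable. The uniformizer, the eighth root of unity, and an element $g\in k$ with $\chi(g)=i$ are parameters.

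Both orbital integrals are integrals over $N\times K$. By the Iwasawa and Cartan decompositions, \eqref{normal} and Lemma~\ref{W}(3), their integrands are products of values of $\psi$, powers of $q$ with piecewise linear exponents, and ratios of two lifts of one matrix. Each lift is a word of bounded length in the Steinberg generators. So the ratio is, piecewise, a product of tame symbols of rational functions, and its level sets are definable.

No square root of $q$ is needed. In $\tau_0$, half-integral powers occur only through the Gauss integrals $\gamma(y_i)|y_i|^{-1/2}$. The half-integral power in \eqref{normal} combines with the one in $T_{\varpi^\lambda}$, since the spinor norm gives $\val\det t\equiv\sum\lambda_i\pmod2$.

The difference is thus $F_0+iF_1$, with $F_0$ and $F_1$ motivic exponential functions. In positive characteristic it vanishes for both embeddings of $\mu_4$ in $\C^*$. So $F_0$ and $F_1$ vanish there, and the transfer principle applies.\qed

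\section*{\it Part III. The Shimura Lift}

\section{The spectral identity}

Let $F$ be global. Let $\Sigma$ be a finite set of places containing a finite place and all places that are not good. Let $c=(c_v)_{v\notin\Sigma}$ be a family of Satake parameters. Write $\varphi\mapsto\varphi_c$ for the projection to the corresponding Hecke eigenspace in $L^2$. This eigenspace lies in the discrete spectrum \cite{MW}. Put $J_c(f)=\W((\Phi_f)_c)$.

\begin{proposition}\label{spectral}
Suppose that $c_v$ is small for some $v\notin\Sigma$. Let $\theta$ and $f$ be regular and matching on $\Sigma$, and equal to $\theta_0$ and $f_0$ elsewhere. Then $P_v\theta$ is rapidly decreasing on $G(F)\backslash G(\A)$, and
\[
I_c(\theta):=P(c_v)^{-1}\W((P_v\theta)_c)=J_c(f).
\]
\end{proposition}

\begin{proof}
Consider the constant term of $\theta$ along the parabolic subgroup of $\GL_m$ of type $(j,m-2j,j)$, restricted to $G(\A)$. By ($\Theta$1), $(z_1\cdots z_j)^2$ acts on it by $q^{-j}$. So $P_v$ kills it. A Siegel set of $G$ lies in a Siegel set of $\GL_m$. There an automorphic form differs from this constant term by a function that decreases rapidly in the $j$-th simple root \cite[I.2]{MW}. Taking the largest simple root gives the first claim, and the same holds for all derivatives.

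By Proposition~\ref{expansion} and Theorem~\ref{FL}, $\W(hP_v\theta)=\W(hP_v\Phi_f)$ for all $h\in\bigotimes_{w\notin\Sigma}\H_w$. The functional $\W$ is continuous on a Sobolev space of fixed level, on which the $h_\lambda$ are bounded commuting self-adjoint operators. So each side is the integral of $h$ against a finite complex measure on a compact set of parameters. By the Stone--Weierstrass theorem the measures are equal. Compare their atoms at $c$.
\end{proof}

\section{Nonvanishing on regular vectors}

\begin{lemma}\label{padic}
Let $F$ be non-archimedean. A Whittaker functional $D$ on $\V$ that factors through an admissible representation and vanishes on regular vectors is zero.
\end{lemma}

\begin{proof}
We prove this for all standard Levi subgroups and all generic characters, by induction on the semisimple rank. The Jacquet modules of $\V$ are its analogues for Levi subgroups, and they come from the open cell \cite{BH}. So all proper constant terms of $D$ vanish, by induction. The functions $g\mapsto D(gf)$ then have compact support modulo $N$ and the center \cite[\S6]{CS}. Their Jacquet modules are admissible submodules of compactly induced representations, so they vanish. Thus these functions form a cuspidal representation.

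Suppose that $D\ne0$, and regard it as a distribution. Let $w$ be maximal among the Bruhat cells meeting its support. Some simple root $\alpha$ has $w\alpha>0$. By equivariance, the support in this cell lies in a submanifold $\{n_1wtn_2:\alpha(t)=\text{const}\}$. The coroot $H_\alpha$ is conormal to this submanifold at $wt$.

Let $K_n$ now be the image of $\varpi^n$ times the integral Lie algebra under the Cayley transform $\mathfrak c$. For every large $n$ there is a point $wt$ of the support, in a fixed compact set, with $D(1_{wtK_n})\ne0$. Put $X=\varpi^{b-2n}H_\alpha$, with $b$ large and fixed. Then $\omega(\mathfrak c(Y))=\psi(\tr XY)$ is a character of $K_n$. By Taylor's formula it is trivial on the translated support. So our cuspidal representation contains an $\omega$-eigenvector.

This is impossible, by the usual argument for split types. Let $L_\alpha$ be the centralizer of $H_\alpha$, with opposite unipotent radicals $U^\pm$. By Hensel's lemma, an element intertwining $\omega$ lies in $K_{n-b'}L_\alpha K_{n-b'}$, with $b'$ independent of $n$. Hence the intertwining elements of $U^\pm$ form compact groups $U_0^\pm\subset K_{n-b'}$ that normalize $\omega$. Modulo $K_n$ these two groups are in perfect duality under $\omega([\,,])$. Translating by $U_0^-$, we find an $\omega$-eigenvector fixed by $U_0^+$. It has a matrix coefficient whose restriction to $U^+$ is the characteristic function of $U_0^+$. The integral of this coefficient over $U^+$ is nonzero, contrary to cuspidality.
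\end{proof}

\begin{proposition}\label{nonzero}
If $J_c\ne0$, then $J_c$ is nonzero on a vector that is regular on $\Sigma$.
\end{proposition}

\begin{proof}
Suppose not, and fix regular vectors at the finite places of $\Sigma$. At infinity $J_c$ is a distribution $D$, a generalized matrix coefficient of a discrete Hilbert sum $\sigma_c$. It has finite order and is supported on $\Delta=0$, where $\Delta$ is the holomorphic equation of the complement of the big cell. So $\Delta^kD=0$ for some $k$. Now $\Delta^kD$ is a generalized matrix coefficient of $\sigma_c\otimes\rho$, with $\rho$ holomorphic and finite dimensional.

Let $\nu$ be a character of the center of the antiholomorphic enveloping algebra. This algebra acts only on the factor $\sigma_c$. We claim that the projection to the $\nu$-eigenspace preserves every closed invariant subspace of $\sigma_c\otimes\rho$. On a fixed type for the maximal compact subgroup, only finitely many summands have character $\nu$, and the real Casimir operator has compact resolvent. Far to the right its resolvent is convolution with a measure. So its Riesz projections, which have finite rank, preserve closed invariant subspaces. Our projection is a finite sum of these composed with an element of the center. This proves the claim.

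It follows that $\Delta^kD_\nu=0$. Thus $D_\nu$ is an eigendistribution of the antiholomorphic Casimir operator, supported off the big cell. It vanishes by Shalika's argument \cite[\S2]{Sha}: along a maximal cell in the support, the Casimir operator would raise the transversal order. So $D=0$.

We may now isolate an irreducible representation at infinity. The resulting functional factors through an admissible representation of the finite places. Applying Lemma~\ref{padic} at one place after another gives $J_c=0$. Over a function field only this last step is needed.
\end{proof}

\begin{lemma}\label{complex}
Let $F=\C$. Let $D$ be a continuous $N$-invariant functional on $\Theta$ with $D\circ T_t=\prod|t_i|^{\nu_i}D$ and $|\operatorname{Re}\nu_i|<\frac12$. If $D$ vanishes on regular vectors, then $D=0$.
\end{lemma}

\begin{proof}
A partial Fourier transform along $Z$ in the induced model gives \eqref{svn} over $\C$. By induction, as in Lemma~\ref{singular}, $D$ has $Z$-spectrum $\{0\}$. If $D\neq0$, then some $D'=E_{1,-1}^aD\ne0$ is killed by $E_{1,-1}$. We use holomorphic vector fields throughout. The functional $D'$ is a highest weight vector for $G$, with $\nu_1$ replaced by $\nu_1'=\nu_1-2a$. The degenerate principal series satisfies
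\[
\sum_kE_{ik}E_{kj}=\tfrac m2E_{ij}-\tfrac{r(r+1)}4\delta_{ij}.
\]
Suppose that all $E_{1j}$ with $j\ne1$ kill $D'$. The relations $(1,1)$ and $(-1,-1)$ then give $\nu_1'\in\{\frac12,1,\frac32\}$.

Otherwise let $j$ be the last index with $E_{1j}D'\ne0$, and let $p$ be its position in the order $\prec$. Put $H_i=E_{ii}-E_{-i,-i}$. Subtracting the relation $(-j,-1)$ from the relation $(1,j)$ gives
\[
(H_1+H_j+m-p+\delta_{j<0})E_{1j}D'=0 .
\]
This says that $\nu_1'\pm\nu_{|j|}=1$, or that $\nu_1'=\frac32$ if $j=0$. Every case contradicts the bound on $\nu$.
\end{proof}

\section{Proof of Theorem~\ref{main}}

(1) Let $c$ be the parameter of $\sigma$ outside a set $\Sigma$ that omits the given good place. Since $\sigma$ is generic, $J_c\ne0$. By Proposition~\ref{nonzero} it is nonzero on a regular $f$. Choose a matching regular $\theta$. By Proposition~\ref{spectral}, $I_c(\theta)\ne0$. So the discrete spectrum of $G$ contains a generic representation with parameter $c$. The unramified components of a residual representation are not tempered, and this gives the last assertion.

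(2) A generic cuspidal $\pi$ lifts to an isobaric sum of unitary cuspidal representations of general linear groups, and its local exponents are less than $\frac12$ in absolute value \cite{CKPS,Lo}. So its parameter $c$ is small. A generic residual representation has generic cuspidal support, so its lift has a non-unitary summand. By the Jacquet--Shalika classification it cannot have parameter $c$. Hence $I_c=I_\Pi$.

If $\pi$ is a lift of a generic $\sigma$, the proof of (1) shows that $I_\Pi$ is nonzero on a regular vector. Conversely, if $I_\Pi$ is nonzero on a regular vector, then $J_c\ne0$ by Proposition~\ref{spectral}. So a generic discrete $\sigma$ has parameter $c$.

(3) Suppose that the period is nonzero on $\Pi$. By (2), we must find a regular vector on which $I_\Pi$ is nonzero. The members of $\Pi$ have the same local lifts, so their local components are the given principal series, with small exponents. The period defines a nonzero equivariant map $\Theta\to\Pi$. Hence $I_\Pi\ne0$.

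We replace the components of a pure tensor by regular ones, one place at a time. Let $D\ne0$ be the resulting functional at $v$. If $v$ is finite, then $D_N\ne0$, since a minimal nonzero constant term factors through a cuspidal representation of a Levi subgroup. The exponents of $D_N$ are small. By Lemma~\ref{singular} it is nonzero on a regular vector, and so $D$ is nonzero on a translate of that vector.

Let $v$ be complex, and suppose that $D$ vanishes on regular vectors. Then so do the leading coefficients of the asymptotic expansion of $D\circ T_t$ \cite[\S15.2]{Wal}. Their torus translates span a nonzero finite dimensional space of $N$-invariant functionals. Choose a torus eigenvector in it. Since $\pi_v$ is spherical with small exponent, its character is a Weyl conjugate of that exponent. This contradicts Lemma~\ref{complex}.\qed

\end{document}
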